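\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sQ}{\mathsf{Q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A $p$-adic Bost--K\"uhn formula}
\author{Claude}
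\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the crystalline Frobenius determines a $p$-adic metric on the Deligne self-pairing of the Hodge bundle $\omega$ of a modular curve. We prove that the resulting $p$-adic arithmetic self-intersection number is $-\deg\omega\cdot\zeta_p'(-1)/\zeta_p(-1)$, where $\zeta_p$ is the Kubota--Leopoldt zeta function. We also prove a version for even Dirichlet characters.
\end{abstract}
\maketitle

\section{Introduction}

Let $\omega$ be the Hodge bundle on the modular curve $X_1(N)$, $N\ge5$. The modular forms $\Delta$ and $c_4$ have no common zero in any characteristic, so the Deligne symbol $\pair{\Delta,c_4}$ generates the line $\pair{\omega,\omega}^{\otimes48}$ over $\Z$. For the Petersson metric, the formula of Bost and K\"uhn~\cite{Kuh} reads
\begin{equation}\label{BK}
\widehat\omega^{\,2}=-\frac1{48}\log\|\pair{\Delta,c_4}\|
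=-\deg\omega\left(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\right).
\end{equation}
There are similar formulas for Shimura curves~\cite{KRY} and for the line with three weighted points~\cite{AB}. Maillot and R\"ossler~\cite{MR} conjecture that, in general, the arithmetic Chern character of a Gauss--Manin bundle in degree $l$ is given by logarithmic derivatives of Artin $L$-functions at $1-l$. The Chowla--Selberg formula belongs to degree $1$, and \eqref{BK} is the basic case of degree $2$.

The $p$-adic counterpart of the Chowla--Selberg formula has long been known. Frobenius matrices of CM elliptic curves are given by the $p$-adic gamma function~\cite{GK,Ogu}, which also gives the derivatives of $p$-adic $L$-functions at $0$~\cite{FG}. Frobenius matrices of hypergeometric equations produce gamma values and $p$-adic $L$-values at positive integers~\cite{Ked,BV,AH}. To our knowledge, no $p$-adic counterpart of the Maillot--R\"ossler formula was known in any degree $l\ge2$. Part of the problem is to define the left hand side. In $p$-adic Arakelov theory~\cite{Bes05} a metric on a line bundle depends on choices, and there is no evident substitute for the Petersson metric. In this paper we define the left hand side of \eqref{BK} $p$-adically, without choices, and compute it.

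To state the result, fix an odd prime $p$. Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$ and $K=W[1/p]$. From now on $\log$ is the $p$-adic logarithm with $\log p=0$. A \emph{$p$-adic metric} on a $K$-line is a $K$-valued function $\log\|\cdot\|$ on its non-zero vectors with $\log\|c\ell\|=\log c+\log\|\ell\|$. A \emph{marked curve} $(B,D)$ is a smooth proper connected curve over $W$ with a finite set of disjoint sections. For an even Dirichlet character $\chi$, let $L_p(s,\chi)$ be the branch of the Kubota--Leopoldt function with
\[
L_p(1-n,\chi)=(1-\chi(p)p^{n-1})L(1-n,\chi)\qquad(n\ge2,\ n\equiv2\bmod p-1).
\]
We write $\zeta_p$ when $\chi$ is trivial, so that $\zeta_p(-1)=(p-1)/12$.

Let $(B,D)$ be a marked curve with $D\neq\emptyset$. Let $E\to B$ be a semi-abelian scheme which is an elliptic curve over $B-D$ and a torus over $D$. Its de Rham cohomology $H$ is an extension of $\omega^{-1}$ by $\omega$. It carries a logarithmic connection with nilpotent residues, and a Frobenius structure~\cite{Katz,Kat89}. We will show that Frobenius acts on the logarithm of the line $\pair{\omega,\omega}$, although it need not lift to $B$ and does not preserve $\omega$. There is then a unique $p$-adic metric compatible with this action (Definition~\ref{metric}).

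\begin{theorem}\label{main}
For this metric,
\[
\frac1{48}\log\|\pair{\Delta,c_4}\|=\deg\omega\cdot\frac{\zeta_p'(-1)}{\zeta_p(-1)}.
\]
In particular, for $N\ge5$ and $p\nmid 2N$, the $p$-adic arithmetic self-intersection number $-\frac1{48}\log\|\pair{\Delta,c_4}\|$ of $\omega$ on $X_1(N)$ is $-\deg\omega\cdot\zeta_p'(-1)/\zeta_p(-1)$.
\end{theorem}

Other characters come from Legendre's differential equation. Let $N>1$ be odd and prime to $p$. The equations with exponents $\pm a/N$ at infinity, $0<a<N/2$, give connections $H_a$ on a cyclic cover of the line. They are defined over $\Q$, are permuted by Frobenius, and contain line bundles $\omega_a$ of degree $a$ (Section~\ref{sec:end}). The same construction gives $p$-adic metrics on the lines $\pair{\omega_a,\omega_a}$. Let $\Lambda$ be the $\overline{\Q}$-span of $\log\Q^\times$.

\begin{theorem}\label{char}
Let $\chi$ be a primitive even character modulo $N$, and let $\ell_a\in\pair{\omega_a,\omega_a}$ be non-zero vectors defined over $\Q$. Then
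\[
\sum_{0<a<N/2}\chi(a)\log\|\ell_a\|\equiv
\frac{L_p'(-1,\chi)}{L_p(-1,\chi)}\sum_{0<a<N/2}\chi(a)\deg\omega_a\pmod\Lambda,
\]
and the last sum is not zero.
\end{theorem}

This has the shape of the Maillot--R\"ossler formula in degree $2$. We do not treat general abelian schemes, or degrees $l>2$.

The proofs have two parts.
\begin{enumerate}
\item We describe $\pair{\omega,\omega}$ in terms of $H$ alone and prove that it is functorial for maps of curves defined only modulo $p$. To do so we cut the curve into pieces on which the map lifts, and correct along the cuts by a Chern--Simons term. Over $\mathbb C$, Eriksson, Freixas i Montplet and Wentworth~\cite{EFW} construct related structures on the second Chern line of a flat bundle.
\item We deform the exponent of Legendre's equation and determine the action of Frobenius from contiguity relations and $p$-adic continuity. This is the method of Dwork and Boyarsky~\cite{Boy} for the gamma function. Here it produces a double gamma function.
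\end{enumerate}

Section~\ref{sec:torsor} describes the Deligne pairing by local symbols, and Section~\ref{sec:frob} constructs the metric. Section~\ref{sec:leg} computes the action of Frobenius for Legendre's equation. Both theorems are deduced in Section~\ref{sec:end}.

\section{The intersection torsor}\label{sec:torsor}

In this section we attach a $K$-torsor to a rank two bundle on a curve, in a way that allows the curve to be cut. It is a logarithmic form of the description of the second Chern class by central extensions by $K_2$ (see~\cite{BD}).

We use the Steinberg group $\St(R)$ of a commutative ring $R$, with its usual elements $x_{ij},w_{ij},h_{ij}$ \cite[\S\S5, 8, 9]{Mil}. It is the universal central extension of the elementary group, with kernel $K_2(R)$. We identify $g\in\GL_2(R)$ with $\diag(g,\det g^{-1})$, and similarly for Lie algebras. A tilde denotes a lift to $\St(R)$, and $\widetilde G(R)$ is the group of all such lifts. The element $h(a)=h_{12}(a)$ lifts $\diag(a,a^{-1})$, and
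\begin{equation}\label{stein}
h(a)h(b)=h(ab)\{a,b\},\qquad
\bigl[\widetilde{\diag}(a_i),\widetilde{\diag}(b_i)\bigr]=\prod_i\{a_i,b_i\}.
\end{equation}
Conjugation by $\widetilde{\diag}(a_i)$ sends $x_{ij}(c)$ to $x_{ij}(a_ic/a_j)$. If the upper left entry of $g$ is a unit, then $g$ has a \emph{Gauss lift}, of the form $x_{21}(\cdot)h_{13}(\cdot)h_{23}(\cdot)x_{12}(\cdot)$. If $R$ is local, every $g$ lifts and $K_2(R)$ is generated by symbols of units~\cite{DS}.

Let $B$ be a smooth proper connected curve over $W$ and $Z$ a finite non-empty set of points of its special fibre. Let $\OO_U$ be the $p$-adically complete ring of the complement $U$ of $Z$. For $e\in Z$ write the completed local ring as $W[[t]]$. Let $\OO_{\EE}$ be the $p$-adic completion of $W((t))$, and $\EE=\EE_e=\OO_\EE[1/p]$. The \emph{pieces} of $B$ are the spectrum of $\OO_U[1/p]$, also denoted $U$, and the \emph{discs} $\operatorname{Spec}W[[t]][1/p]$. Their closed points partition those of $B_K$. We call $e$ an \emph{end}, both of $U$ and of its own disc. At a closed point $x$ put
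\[
(f,g)_x=\tr_{K(x)/K}\log\bigl((g^{\ord_xf}/f^{\ord_xg})(x)\bigr).
\]

\begin{lemma}\label{symbol}
There is a unique Steinberg symbol $(\ ,\ )_e:K_2(\EE)\to K$ such that
\begin{enumerate}
\item on $\operatorname{Frac}W[[t]]$ it is the sum of the $(\ ,\ )_x$ over the points of the disc;
\item $(f,g)_e=\Res(\log g\cdot\dlog f)$ whenever $g\in1+p\OO_\EE$.
\end{enumerate}
On the function field of $U$ we have $\sum_{x\in U}(\ ,\ )_x+\sum_{e\in Z}(\ ,\ )_e=0$.
\end{lemma}

Up to sign, this is the logarithm of Kato's residue symbol~\cite{Kat83}. On annuli it is Besser's double index of two logarithms~\cite{Bes00}. As in \cite[\S4]{Bes22}, each cut will occur twice, with opposite signs.

\begin{proof}
Define the symbol on $M=\operatorname{Frac}W[[t]]$ by (1). To check (2) on $M$, we may extend scalars and compute residues on a thin annulus. An element of $M\cap(1+p\OO_\EE)$ has as many zeros as poles in the disc. By Weierstrass preparation it suffices to treat the pairs
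\[
(f,g)=(\text{unit},\text{unit}),\quad(t-b,\text{unit}),\quad(\text{unit},1-a/t),\quad(t-b,1-a/t),
\]
where $|a|,|b|<1$ and units are taken on the disc. Both sides then equal $0$, $\log g(b)$, $\log f(0)-\log f(a)$ and $0$ respectively. Thus $(f,g)_e\in p^nW$ if $g\equiv1\bmod p^n$. As $M$ is $p$-adically dense in $\EE$, the symbol extends uniquely.

For $0\ne f\in\OO_U$, the ideal $(f)$ of $\OO_U[1/p]$ is closed of finite codimension, so algebraic functions are dense in it. Hence $K(U)^\times$ is generated by $K(B)^\times$ and $1+p\OO_U$. The last assertion is Weil reciprocity when $f,g\in K(B)^\times$. When $g\in1+p\OO_U$ it is the residue theorem for $\log g\cdot\dlog f$.
\end{proof}

Let $v$ be a closed point or an end, and let $F_v$ be the completed function field at the point, or $\EE$. Pushing out $\widetilde G(F_v)$ along $(\ ,\ )_v$ gives a central extension $\widetilde G_v$ of $\GL_2(F_v)$ by $K$. We write the action of $K$ additively. At a closed point $x$ the symbol kills $K_2(\widehat\OO_x)$, so we may regard $\GL_2(\widehat\OO_x)$ as a subgroup of $\widetilde G_x$. Frames are written as rows.

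\begin{definition}
Let $Y$ be $B_K$ or a piece. Let $H$ be a rank two bundle on $Y$, with a frame $\varepsilon_e$ over $\EE_e$ at each end. Consider data $(\beta,(\tilde g_v))$, where $\beta$ is a frame at the generic point and $\tilde g_v\in\widetilde G_v$. We require that $\beta g_x$ be a frame at $x$, that $\beta g_e=\varepsilon_e$, and that $\tilde g_x\in\GL_2(\widehat\OO_x)$ for almost all $x$. The set $L(Y,H,\varepsilon)$ consists of such data modulo
\begin{enumerate}
\item multiplying the $\tilde g_x$ on the right by elements of $\GL_2(\widehat\OO_x)$;
\item replacing $(\beta,(\tilde g_v))$ by $(\beta g,(\tilde g^{-1}\tilde g_v))$, for $\tilde g\in\widetilde G(K(Y))$;
\item adding to finitely many $\tilde g_v$ constants with sum zero, where the constant at the end of a disc is counted with a minus sign.
\end{enumerate}
For $Y=B_K$ we write $L(H)$.
\end{definition}

By Weil reciprocity and Lemma~\ref{symbol}, adding constants at a closed point makes this set a $K$-torsor. We omit components equal to $1$ from the notation. A global frame $\varepsilon$, used also at the ends, gives the element $[\varepsilon]$ with $\beta=\varepsilon$ and all components equal to $1$. Taking $\beta$ over $K(B)$, and the same $\tilde g_e$ on both sides of each end, gives a decomposition as a sum of torsors
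\begin{equation}\label{glue}
L(H)=L(U,H,\varepsilon)+\sum_{e\in Z}L(\text{disc of }e,H,\varepsilon_e).
\end{equation}
In the same way one can cut further discs out of $U$.

\begin{proposition}\label{deligne}
Let $H$ be a rank two bundle on $B_K$ with a line subbundle $\omega$ and a trivialization of $\det H$. There is a canonical map $\pair{\omega,\omega}-\{0\}\to L(H)$ which turns multiplication by $c$ into addition of $\log c$.
\end{proposition}

\begin{proof}
The line $\pair{\omega,\omega}$ is generated by symbols $\pair{\alpha,\alpha'}$ of rational sections with disjoint divisors. The relations are $\pair{\alpha,f\alpha'}=f(\operatorname{div}\alpha)\pair{\alpha,\alpha'}$ and its mirror image~\cite{Del}.

Use only frames of determinant $1$ whose second vector lies in $\omega$. All transition matrices are then lower triangular. The elements $x_{21}(\cdot)$ form a normal subgroup of their lifts, which we may divide out. Send $\pair{\alpha,\alpha'}$ to the element for which $\beta$ has second vector $\alpha$ and $\tilde g_x=h(\alpha/\alpha')$ on the support of $\operatorname{div}\alpha$. By \eqref{stein}, replacing $\alpha'$ by $f\alpha'$ adds $\log f(\operatorname{div}\alpha)$. Relation (2) with $\tilde g=h(\alpha/\alpha')$ shows that the element is symmetric in $\alpha$ and $\alpha'$.
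\end{proof}

Finally we consider modifications at a $K$-point $x$ with parameter $z$. Put $V_n=\diag(z^{-n},z^n)$. Given a frame $\delta$ of $H$ at $x$, let $H'$ be the bundle which equals $H$ away from $x$ and has the frame $\delta V_n$ at $x$. Define
\[
\mu^n_\delta:L(H)\to L(H')
\]
by choosing data with $\beta g_x=\delta$ and multiplying $\tilde g_x$ on the right by $h(z^{-n})$. By \eqref{stein}, $\mu^{n'}_{\delta V_n}\circ\mu^n_\delta=\mu_\delta^{n+n'}$.

\begin{lemma}\label{change}
Let $n\ge1$, and suppose that the frames $\delta$ and $\delta u$ give the same $H'$. Let $(u_1,u_2)$ be the diagonal of $u$ at $z=0$, which is also that of $V_n^{-1}uV_n$. Then $\mu^n_{\delta u}=\mu^n_\delta+n\log(u_1/u_2)$.
\end{lemma}

\begin{proof}
The hypothesis says that $z^{2n}$ divides $u_{21}$. So we may treat the three Gauss factors of $u$ separately. The unipotent factors do not change the map, since $h(z^{-n})$ conjugates their lifts to elements $x_{ij}(c)$ with $c\in K[[z]]$. The diagonal factor contributes the commutator $(u_1,z^{-n})_x+(u_2,z^n)_x$.
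\end{proof}

\section{The action of Frobenius}\label{sec:frob}

In this section we show that a connection makes $L(H)$ functorial for maps modulo $p$. We begin with a single end.

A \emph{map of ends} $\psi:\OO_{\EE'}\to\OO_\EE$ of degree $d>0$ substitutes for the variable $t$ of $\EE'$ an element whose reduction has order $d$. It multiplies residues by $d$. Let $P_m$ be the local ring of all divided power series $\sum a_ku^k/k!$ in $u=(u_1,\dots,u_m)$ with $a_k\in\OO_{\EE'}$. We call $u=0$ the diagonal. Let $\iota_0:\OO_{\EE'}\to P_m$ be the inclusion, and $\iota_i(f)=\sum f^{(k)}u_i^k/k!$.

Suppose that $\psi_0,\dots,\psi_m$ are maps of ends which agree modulo $p$. As $p$ is odd, $u_i\mapsto\psi_i(t)-\psi_0(t)$ defines a homomorphism $\Psi:P_m\to\OO_\EE$ with $\Psi\iota_i=\psi_i$. Differential forms on $P_m$ are taken in $dt$ and the $du_i$. By the divided power Poincar\'e lemma, a closed $2$-form $\Theta$ has a primitive $\int\Theta$ whose pullback to the diagonal is zero. It is unique up to an exact form, so $\Res\Psi\int\Theta$ is well defined.

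\begin{lemma}\label{homotopy}
If $s\in K_2(P_m)$ is trivial on the diagonal, then $(\Psi s)_e=-\Res\Psi\int\dlog s$.
\end{lemma}

\begin{proof}
Write $s$ as a product of symbols $\{f,g\}$. Put $f=f_0\exp a$ and $g=g_0\exp b$, where $f_0,g_0\in\OO_{\EE'}^\times$ and $a,b$ vanish on the diagonal. By Lemma~\ref{symbol},
\[
(\Psi f,\Psi g)_e-(\Psi f_0,\Psi g_0)_e=\Res\Psi(b\dlog f-a\dlog g_0).
\]
The form in brackets vanishes on the diagonal. Its differential is $-\dlog f\wedge\dlog g$, because $\dlog f_0\wedge\dlog g_0=0$. Finally, the product of the $\{f_0,g_0\}$ is trivial.
\end{proof}

\begin{corollary}\label{degree}
A map of ends of degree $d$ multiplies the symbol by $d$.
\end{corollary}

\begin{proof}
Any map of ends is congruent modulo $p$ to one coming from a finite map of discs. For the latter the claim follows from Lemma~\ref{symbol}(1) and continuity. Congruent maps give the same symbol on units, by Lemma~\ref{homotopy} for $s=\iota_1\{f,g\}/\iota_0\{f,g\}$, where $\dlog s=0$. Symbols with an entry $p$ vanish, since $\log p=0$.
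\end{proof}

The correction term comes from the Wess--Zumino cocycle (compare~\cite{Blo}). For a ring $R$ containing $1/2$, the expression $\frac12\tr(g^{-1}dg\wedge dg'\,g'^{-1})$ is a $2$-cocycle on matrices. By universality there is a unique map $w:\St(R)\to\Omega^2_R$ with
\[
w(\tilde g\tilde g')=w(\tilde g)+w(\tilde g')+\tfrac12\tr(g^{-1}dg\wedge dg'\,g'^{-1}).
\]
The commutator formula in \eqref{stein} gives $w=\dlog$ on symbols. For a matrix $A$ of $1$-forms put
\[
A^g=g^{-1}Ag+g^{-1}dg,\qquad\Theta(A,\tilde g)=w(\tilde g)+\tfrac12\tr(A\wedge dg\,g^{-1}).
\]
Expanding both sides shows that
\begin{equation}\label{cocycle}
\Theta(A,\tilde g\tilde g')=\Theta(A,\tilde g)+\Theta(A^g,\tilde g').
\end{equation}

Now let $\nabla\varepsilon=\varepsilon A$ be a rank two connection over $\OO_{\EE'}$. Its Taylor matrix is the unique $T\in\GL_2(P_1)$ which is $1$ on the diagonal and satisfies $(\iota_1A)^T=\iota_0A$. For $\psi_0\equiv\psi_1\bmod p$ it identifies the two pullbacks, by $\psi_0^*\varepsilon=(\psi_1^*\varepsilon)\Psi(T)$. Choose a lift $\tilde T$ which is $1$ on the diagonal and put
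\[
\tau(\psi_1,\psi_0)=\Psi(\tilde T)+\Res\Psi\int\Theta(\iota_1A,\tilde T)\ \in\widetilde G_e.
\]
Every $2$-form on $P_1$ is closed, so this makes sense. By Lemma~\ref{homotopy} it does not depend on $\tilde T$.

\begin{lemma}\label{tau}
The elements $\tau$ have the following properties.
\begin{enumerate}
\item $\tau(\psi_2,\psi_1)\tau(\psi_1,\psi_0)=\tau(\psi_2,\psi_0)$.
\item They are compatible with composition with a map of ends on either side. In particular they do not depend on the variable $t$.
\item If $g\in\GL_2(\EE')$ and $A^g$ is integral, then replacing $\varepsilon$ by $\varepsilon g$ replaces $\tau$ by $\psi_1(\tilde g)^{-1}\tau\,\psi_0(\tilde g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pull $\tilde T$ back to $P_2$ in three ways. Then $\tilde T_{21}\tilde T_{10}=\tilde T_{20}\,s$, where $s\in K_2(P_2)$ is trivial on the diagonal. Apply \eqref{cocycle} and Lemma~\ref{homotopy}.

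For (2), a map into $\OO_{\EE'}$ induces a map of the rings $P_1$, which respects the whole construction. A map out of $\OO_\EE$ multiplies both symbols and residues by its degree.

For (3), consider the lift $\iota_1(\tilde g)^{-1}\tilde T\iota_0(\tilde g)$ of the new Taylor matrix over $P_1[1/p]$. By \eqref{cocycle} it gives the same $\Theta$, as the two extra terms are pullbacks of $2$-forms on $\EE'$. This proves (3) for $g\in\GL_2(\OO_{\EE'})$. By the theory of elementary divisors it remains to treat $g=\diag(p^i,p^j)$. Take for $\tilde T$ the Gauss lift. Its conjugate differs from the Gauss lift of the new Taylor matrix by symbols with an entry $p$. These are killed both by $w$ and by $(\ ,\ )_e$.
\end{proof}

A \emph{map modulo $p$} of marked curves $f:(B,D)\to(B',D')$ is a finite map of special fibres with $f^{-1}(D')=D$ as sets. A \emph{connection} on $(B',D')$ will mean a rank two bundle $H$ over $W$ with a connection having logarithmic poles along $D'$.

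Choose $Z'$ on $B'$, and put $Z=f^{-1}(Z')$. Choose lifts $\psi_U$ of $f$ on $U$, and $\psi_e$ on each disc. We require that a local equation of $D'$ pull back to a unit times a power of a local equation of $D$. Such lifts exist when $Z'$ contains the reduction of $D'$, and they induce maps of ends. The crystalline pullback $f^*H$ is obtained by gluing $\psi_U^*H$ to the $\psi_e^*H$ by the Taylor matrices, and algebraizing.

On each piece the lift is finite flat. It multiplies every local symbol by the local degree, by Corollary~\ref{degree} in the case of ends. Applying it to $\beta$ and to the $\tilde g_v$ therefore gives a map on the torsors of the pieces. We define
\[
f^*:L(H)\to L(f^*H)
\]
as follows. Decompose an element by \eqref{glue}, using integral frames at the ends, and pull back the summands. In the summand for $U$, multiply each $\tilde g_e$ on the right by $\tau(\psi_U,\psi_e)$. The frames on the two sides of each end now agree, and we add the summands by \eqref{glue}.

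\begin{proposition}\label{funct}
The following hold.
\begin{enumerate}
\item $f^*(\ell+a)=f^*\ell+(\deg f)a$ for $a\in K$.
\item For given lifts, $f^*$ depends only on the generic fibre of the connection. It is unchanged by enlarging $Z'$, and is compatible with composition.
\item If the residues of $H$ are nilpotent, $f^*$ is independent of the lifts.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds because the local degrees add up to $\deg f$. In (2), independence of the frames and of the integral model is Lemma~\ref{tau}(3). On a new disc we use the restriction of $\psi_U$, so that $\tau=1$. Compatibility with composition follows from Lemma~\ref{tau}(1) and (2).

For (3), enlarge $Z'$ so that it contains the reduction of $D'$, and so that $U'$ has an \'etale coordinate $t$ and a frame of $H$. We change the lift from $\psi_1$ to $\psi_0$ on one piece at a time, using a global integral frame $\varepsilon$ on the piece of $B'$ below it. By Lemma~\ref{tau}(1), we must show that multiplying the end components of $[\psi_1^*\varepsilon]$ by $\tau(\psi_1,\psi_0)$ gives $[\psi_0^*\varepsilon]$.

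Suppose first that the piece has no marked point. Then $T$, its Gauss lift and $\int\Theta$ are defined over divided power series with coefficients in the ring of the piece. Multiplying the end components by $\Psi(\tilde T)$ gives exactly $[\psi_0^*\varepsilon]$. The difference is the sum, over the ends, of the residues of the regular form $\Psi\int\Theta$. It is therefore zero.

On a disc marked at $t=0$, use divided power series in $v=u/t$ over $W[[t]]$. The map $\Psi$ sends these to functions on the disc. The matrix $T$ has entries in this ring, and equals $(1+v)^{-\Res A}$ at $t=0$. The form $w(\tilde T)$ is regular. The polar part of $\Theta$ is thus a multiple of $\tr((\Res A)^2)=0$. So $\Psi\int\Theta$ is regular again, and the same argument applies.
\end{proof}

Let $\sigma$ be the Frobenius of $W$. The relative Frobenius $F:B\to B^\sigma$ is a map modulo $p$. Let $H_i$, $i\in\Z/n$, be connections on $(B,D)$ with nilpotent residues and trivial determinant. Suppose given horizontal isomorphisms $F^*H_i^\sigma\cong H_{i+1}$ on the generic fibre. Transport by $\sigma$, followed by $F^*$, gives maps
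\[
\Fr:L(H_i)\to L(H_{i+1}),\qquad\Fr(\ell+a)=\Fr(\ell)+p\sigma(a).
\]
As $1-p^n\sigma^n$ is bijective on $K$, there are unique $o_i\in L(H_i)$ with $\Fr(o_i)=o_{i+1}$.

\begin{definition}\label{metric}
For $\ell\in L(H_i)$ put $\log\|\ell\|=\ell-o_i$. Given a line subbundle $\omega\subset H_i$ and a trivialization of $\det H_i$, Proposition~\ref{deligne} turns this into a $p$-adic metric on $\pair{\omega,\omega}$. In Theorem~\ref{main} we take $n=1$ and trivialize $\det H$ by the cup product.
\end{definition}

Multiplying the given isomorphisms by constants does not change $\Fr$. Indeed, we may take all $g_x$ in the perfect group $\SL_2(F_x)$, and their lifts commute with lifts of scalar matrices. In our applications the monodromy is Zariski dense in $\SL_2$, so $\Fr$ depends only on the connections.

\begin{corollary}\label{cover}
Let $f$ be a finite morphism of marked curves over $W$, with $f^{-1}(D')=D$ as sets. Then $\log\|\pair{f^*\alpha,f^*\alpha'}\|=\deg f\cdot\log\|\pair{\alpha,\alpha'}\|$.
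\end{corollary}

\begin{proof}
The map $f$ commutes with Frobenius modulo $p$. By Proposition~\ref{funct}, $f^*$ commutes with $\Fr$, and so preserves the $o_i$. The map of Proposition~\ref{deligne} commutes with $f^*$ by its construction.
\end{proof}

\section{The Frobenius map for Legendre's equation}\label{sec:leg}

In this section we compute $F^*$ on the $t$-line marked at $0,1,\infty$. Put $z=1/t$ and $X=2t-1$. For $\nu\in\Z_p$ let $H(\nu)$ be the trivial bundle with frame $\varepsilon=(\varepsilon_1,\varepsilon_2)$ and connection matrix
\[
A(\nu)=\nu\begin{pmatrix}X&1\\-1&-X\end{pmatrix}\frac{dX}{X^2-1}
=\nu\Bigl(N_0\frac{dt}t+N_1\frac{dt}{t-1}\Bigr).
\]
The matrices $N_0=\frac12\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$ and $N_1=\frac12\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$ are nilpotent, with sum $\diag(1,-1)$. A horizontal line subbundle would have degree $\pm\nu$, so $H(\nu)$ is irreducible when $\nu\notin\Z$. For $\nu\ne0,-1$, direct multiplication gives the contiguity relation
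\[
A(\nu)^{S_\nu}=A(\nu+1),\qquad S_\nu=\begin{pmatrix}(2\nu+1)X&\nu+1\\-\nu&0\end{pmatrix}.
\]

We first work out the effect of such matrices on the torsor. Call $S\in\GL_2(K[t])$ \emph{standard of degree} $n\ge0$ if
\begin{equation}\label{standard}
S=u\,V_n\diag(c_1,c_2)\,u',\qquad u,u'\in\GL_2(K[[z]]),\quad u\equiv u'\equiv1\bmod z,
\end{equation}
with $c_1,c_2\in K^\times$. The trivial bundle with frame $\varepsilon S$ is then a modification at $\infty$ of the one with frame $\varepsilon$. By Lemma~\ref{change} the map $\mu_S=\mu^n_{\varepsilon u}$ depends only on $S$. Put
\[
r(S)=\log(c_1/c_2),\qquad\kappa(S)=[\varepsilon S]-\mu_S[\varepsilon].
\]
Constant diagonal matrices are standard of degree $0$, with $\kappa=0$.

\begin{lemma}\label{law}
If $S,S'$ are standard of degrees $n,n'$, then $SS'$ is standard of degree $n+n'$, and
\[
r(SS')=r(S)+r(S'),\qquad\kappa(SS')=\kappa(S)+\kappa(S')+n'r(S).
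\]
For $\nu\neq0,-1,-\frac12$ the matrix $S_\nu$ is standard of degree $1$, and
\[
r(S_\nu)=\log\frac{2\nu(2\nu+1)^2(2\nu+2)}{\nu^2(\nu+1)^2},\qquad
\kappa(S_\nu)=\log\frac{2\nu(2\nu+1)}{\nu^2}.
\]
\end{lemma}

\begin{proof}
Write $S=uCu'$ and $S'=vC'v'$ as in \eqref{standard}, with $C,C'$ diagonal. Factor $u'v=b_-b_+$, with $b_-$ lower triangular, $b_+$ upper triangular, and both congruent to $1$. Then
\[
SS'=(uCb_-C^{-1})\,CC'\,(C'^{-1}b_+C'v')
\]
is a standard form. For $\delta=\varepsilon uCb_-C^{-1}$, the frame $\delta V_n$ agrees at $\infty$ with $\varepsilon S\diag(c_1,c_2)^{-1}$. Lemma~\ref{change} now gives $\mu_{SS'}=\mu_{S'}\mu_S-n'r(S)$, which proves the first assertion.

The Gauss decomposition of $S_\nu$ gives a standard form with $c_1=2(2\nu+1)$ and $c_1c_2=\nu(\nu+1)$. This gives $r(S_\nu)$. With $y=-(2\nu+1)X/\nu$, a lift of $S_\nu$ over $K[t]$ is $x_{12}(y)$ times an element of $\St(K)$. At $\infty$ we have
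\[
x_{12}(y)=x_{21}(1/y)\,h(y)\,w_{12}(1)\,x_{21}(1/y),\qquad
h(y)=h(z^{-1})h(yz)+\log\bigl((yz)(\infty)\bigr).
\]
All factors other than $h(z^{-1})$ are defined over $K[[z]]$. Hence $\kappa(S_\nu)$ is the logarithm of $(yz)(\infty)=-2(2\nu+1)/\nu$.
\end{proof}

We define $F^*$ using $Z=\{1\}$, the lift $\varphi(t)=t^p$ on $U$, and the lift $\varphi_1(t)=1+(t-1)^p$ on the disc. We have $\varphi_1^*\varepsilon=(\varphi^*\varepsilon)\Psi(T)$ with $\Psi(T)\equiv1\bmod p$. The ring $\OO_\EE$ is the direct sum of $W[[t-1]]$ and the functions in $\OO_U$ vanishing at $\infty$. Successive approximation therefore gives a factorization
\[
\Psi(T)=G_-G_+^{-1},\qquad G_-\in\GL_2(\OO_U),\quad G_+\in\GL_2(W[[t-1]]),
\]
with $G_\pm\equiv1\bmod p$ and $G_-(\infty)=1$. Thus $\varepsilon^F=(\varphi^*\varepsilon)G_-=(\varphi_1^*\varepsilon)G_+$ is a global frame of $F^*H(\nu)$.

In this frame the residues at $0$ and $1$ are $p\nu$ times the nilpotent matrices $G_-(0)^{-1}N_0G_-(0)$ and $G_+(1)^{-1}N_1G_+(1)$. The residue at $\infty$ shows that their sum is $\diag(1,-1)$. (For $\nu=0$ we have $G_\pm=1$.) Any two nilpotent matrices with this sum are $g^{-1}N_0g$ and $g^{-1}N_1g$ for a unique $g=g(\nu)$ of the form $\diag(1,*)$. We may therefore identify
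\[
F^*H(\nu)=H(p\nu),\qquad\varepsilon^F=\varepsilon\,g(\nu),
\]
on generic fibres. Put
\[
\rho(\nu)=r(g(\nu)),\qquad c(\nu)=F^*[\varepsilon]-[\varepsilon^F].
\]

\begin{lemma}\label{cont}
The functions $\rho$ and $c$ are continuous on $\Z_p$ and vanish at $0$.
\end{lemma}

\begin{proof}
The coefficients of $T$ are polynomials in $\nu$, and the factorization can be carried out over the restricted power series ring $\OO_\EE\langle\nu\rangle$. This gives the continuity of $\rho$. Using Gauss lifts throughout, we have
\[
c(\nu)=\bigl(\tilde G_-^{-1}\Psi(\tilde T)\tilde G_+\bigr)_e+\Res\Psi\int\Theta.
\]
The second term lies in $W\langle\nu\rangle$. The first is obtained by specializing an element of $K_2$ of the local ring $\OO_\EE+p\OO_\EE\langle\nu\rangle$. That element is a product of symbols of units, so this term is continuous by Lemma~\ref{symbol}(2). At $\nu=0$ all the matrices are $1$.
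\end{proof}

For $y\in\Z_p$ let $\log^*y=\log y$ if $y$ is a unit, and $\log^*y=0$ otherwise. For $i=0,1$ let $\gamma_i$ be the continuous function on $\Z_p$ given on positive integers by
\[
\gamma_i(y)=\sum_{0<j<y}j^i\log^*j.
\]
Thus $\gamma_0$ is the logarithm of Morita's gamma function. The difference equations give $\gamma_0(1-y)=-\gamma_0(y)$ and $\gamma_1(1-y)=\gamma_1(y)$. Put
\begin{align*}
\sR(y)&=\gamma_0(2y)+\gamma_0(2y+1)-2\gamma_0(y)-2\gamma_0(y+1),\\
\sQ(y)&=2y\gamma_0(2y)-4y\gamma_0(y)-\gamma_1(2y)+4\gamma_1(y).
\end{align*}
These functions vanish at $0$ and satisfy
\begin{equation}\label{diff}
\sR(y+1)-\sR(y)=r^*(y),\qquad\sQ(y+1)-\sQ(y)=\sR(y)+\kappa^*(y).
\end{equation}
Here $r^*(y)$ and $\kappa^*(y)$ are given by the formulas for $r(S_y)$ and $\kappa(S_y)$ in Lemma~\ref{law}, with $\log^*$ applied separately to each of $2y$, $2y+1$, $2y+2$, $y$ and $y+1$.

\begin{proposition}\label{formula}
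For all $\nu\in\Z_p$ we have $\rho(\nu)=-\sR(p\nu)$ and $c(\nu)=-\sQ(p\nu)$.
\end{proposition}

\begin{proof}
Suppose first that $\nu\notin\Q$. The matrix $S_\nu$ identifies the generic fibres of $H(\nu)$ and $H(\nu+1)$ away from $\infty$, hence also those of their pullbacks. The two frames $\varepsilon^F$ are related by
\[
S^F=G_-(\nu)^{-1}\varphi(S_\nu)G_-(\nu+1),
\]
where we display the dependence of $G_-$ on the parameter. This matrix is standard of degree $p$, with $r(S^F)=r(S_\nu)$. Since $\varphi(z)=z^p$, Proposition~\ref{funct}(2) gives $F^*\mu_{S_\nu}=\mu_{S^F}F^*$. Applying this to $[\varepsilon]$ we get
\[
c(\nu+1)-p\kappa(S_\nu)=c(\nu)-\kappa(S^F).
\]
Put $M_\nu=S_{p\nu}S_{p\nu+1}\cdots S_{p\nu+p-1}$. As $H(p\nu)$ is irreducible, $S^F$ is a scalar multiple of $g(\nu)^{-1}M_\nu g(\nu+1)$. Lemma~\ref{law} then gives
\begin{equation}\label{rec}
\begin{aligned}
\rho(\nu+1)-\rho(\nu)&=r(S_\nu)-r(M_\nu),\\
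c(\nu+1)-c(\nu)&=p\kappa(S_\nu)-\kappa(M_\nu)+p\rho(\nu).
\end{aligned}
\end{equation}
By continuity these equations also hold when $\nu$ is a positive integer $n$.

Define $\sR_0$ and $\sQ_0$ on positive integers in the same way as $\sR$ and $\sQ$, with $\log$ in place of $\log^*$. They satisfy \eqref{diff} with $r(S_y)$ and $\kappa(S_y)$ in place of $r^*(y)$ and $\kappa^*(y)$. By Lemma~\ref{law},
\[
r(M_n)=\sR_0(pn+p)-\sR_0(pn),\qquad
\kappa(M_n)=\sQ_0(pn+p)-\sQ_0(pn)-p\sR_0(pn).
\]
Separating the multiples of $p$ in the sums, and using $\log p=0$, we find
\[
\sR_0(pn)=\sR(pn)+\sR_0(n),\qquad\sQ_0(pn)=\sQ(pn)+p\sQ_0(n).
\]
The first equation of \eqref{rec} now says that $\rho(n)+\sR(pn)$ is constant. By density and Lemma~\ref{cont}, $\rho(\nu)+\sR(p\nu)$ vanishes on $\Z_p$. The second equation then says that $c(n)+\sQ(pn)$ is constant, and we conclude in the same way.
\end{proof}

\section{End of the proofs}\label{sec:end}

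We now pass to a cover on which the residues can be made nilpotent. Let $N>1$ be prime to $p$, and let $\pi$ be the map $t=k^N$. We mark the $k$-line at $0$, $\infty$ and the $N$-th roots of unity. At $\infty$ we use the parameter $1/k$, so that now $V_n=\diag(k^n,k^{-n})$.

For $0<|a|\le N/2$ let $H_a$ be the modification of $\pi^*H(a/N)$ with frame $\varepsilon V_{-a}$ at $\infty$. In this frame the coefficient of $dk/k$ in the connection matrix has diagonal entries $O(k^{-N})$ and off-diagonal entries $O(k^{-N\pm2a})$. So $H_a$ has logarithmic poles and nilpotent residues. Its monodromy is Zariski dense in $\SL_2$, because that of $H(a/N)$ is irreducible and generated by two unipotent elements. Put
\[
\ell_a=\bigl(\varepsilon,\ h(k^{-a})\text{ at }\infty\bigr)\in L(H_a).
\]
For $a>0$ let $\omega_a=\OO(a\infty)\varepsilon_2\subset H_a$, and trivialize $\det H_a$ by $\varepsilon_1\wedge\varepsilon_2$. Then $\ell_a$ is the image of $\pair{\varepsilon_2,k^a\varepsilon_2}$. Exchanging $\varepsilon_1$ and $\varepsilon_2$ identifies $H_{-a}$ with $H_a$.

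\begin{proposition}\label{step}
Let $0<a'\le N/2$, and write $pa'=a+mN$ with $-N/2<a\le N/2$. Put $\nu=a/N$, $\nu'=a'/N$ and $\Phi=S_\nu S_{\nu+1}\cdots S_{\nu+m-1}\,g(\nu')$. Then $F^*H_{a'}\cong H_a$ on the generic fibre, and
\[
F^*\ell_{a'}-\ell_a=N\bigl(c(\nu')+\kappa(\Phi)\bigr)-pa'\,r(\Phi).
\]
\end{proposition}

\begin{proof}
Write $\varepsilon$ and $\varepsilon'$ for the frames of $H(\nu)$ and $H(\nu')$. Lift Frobenius by $k\mapsto k^p$ over $U$, and by the lifts of $\varphi_1$ on the remaining discs. These lifts commute with $\pi$, so $F^*\pi^*=\pi^*F^*$. Setting $\varepsilon'^F=\varepsilon\Phi$ identifies $F^*H_{a'}$ with $H_a$ away from $\infty$. Both have nilpotent residue at $\infty$, so the identification extends there.

Let $u,c_1,c_2$ come from a standard form \eqref{standard} of $\Phi$. We have $u\equiv1\bmod k^{-N}$ and $|2a|\le N$. Hence $\delta=\varepsilon uV_{-a}$ is a frame of $H_a$ at $\infty$. Conjugating the Gauss factors of $u$ by $h(k^{-a})$ shows that $\ell_a=(\varepsilon,\tilde u\,h(k^{-a}))$. Therefore
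\[
\mu_\delta^{pa'}(\ell_a)=\pi^*\mu_\Phi[\varepsilon]=[\varepsilon'^F]-N\kappa(\Phi).
\]
For the frame $\delta'=(\varphi^*\varepsilon')V_{-pa'}$ of $F^*H_{a'}$ we have
\[
\mu_{\delta'}^{pa'}(F^*\ell_{a'})=F^*\pi^*[\varepsilon']=[\varepsilon'^F]+Nc(\nu').
\]
Both $\delta'V_{pa'}$ and $\delta V_{pa'}\diag(c_1,c_2)$ agree with $\varepsilon'^F$ at $\infty$. So $\mu_{\delta'}^{pa'}=\mu_\delta^{pa'}+pa'r(\Phi)$ by Lemma~\ref{change}, and the formula follows.
\end{proof}

The $H_a$ thus fall into cycles under Frobenius, and $x_a=\log\|\ell_a\|$ is defined. The $\ell_a$ are fixed by $\sigma$, and the differences in Proposition~\ref{step} lie in $\Q_p$. Hence $x_a\in\Q_p$, and
\begin{equation}\label{xa}
px_{a'}-x_a=N\bigl(c(\nu')+\kappa(\Phi)\bigr)-pa'\,r(\Phi).
\end{equation}

\begin{lemma}\label{zeta}
We have $\gamma_1(\frac12)=\frac12\zeta_p(-1)\log2-\frac32\zeta_p'(-1)$. For a primitive even character $\chi$ modulo $N$,
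\[
N\sum_{0<b<N}\chi(b)\gamma_1(b/N)=L_p'(-1,\chi)+L_p(-1,\chi)\log N.
\]
\end{lemma}

\begin{proof}
For $y\in\Z_p$ define $y'\in\Z_p$ by $py'-y\in\{0,\dots,p-1\}$. In terms of Bernoulli polynomials, the continuous function interpolating $\sum_{0<j<y,\ p\nmid j}j^{n-1}$ is
\[
\Sigma_n(y)=\frac{B_n(y)-p^{n-1}B_n(y')-(1-p^{n-1})B_n}{n}.
\]
Let $n$ tend to $2$ $p$-adically, with $n\equiv2\bmod p-1$. Then $(j^{n-1}-j)/(n-2)$ tends to $j\log j$ uniformly on units. So $\gamma_1(y)$ is the derivative of $\Sigma_n(y)$ at $n=2$.

For $y=\frac12$ we have $y'=\frac12$ and $B_n(\frac12)=(2^{1-n}-1)B_n$. For $y=b/N$ we have $y'=b'/N$, with $0<b'<N$ and $pb'\equiv b\bmod N$. Therefore
\[
\Sigma_n(\tfrac12)=(2-2^{1-n})\zeta_p(1-n),\qquad
\sum_b\chi(b)\Sigma_n(b/N)=-N^{1-n}L_p(1-n,\chi).
\]
Differentiating these identities proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first reduce to the family $y^2=x(x-1)(x-t)$ with $t=k^2$. It has multiplicative reduction at $k=0,\pm1,\infty$. The complement of these points is finite \'etale over the moduli stack of elliptic curves over $W$. So $E$ becomes a pullback of this family on a connected finite \'etale cover of $B-D$. By Abhyankar's lemma, the normalization of $B$ in this cover is a marked curve. It is finite over the $j$-line, and hence over the $k$-line. The monodromy on it has finite index in $\SL_2(\Z)$, so the two pulled back Frobenius structures agree up to a scalar. By Corollary~\ref{cover}, the ratio $\log\|\pair{\Delta,c_4}\|/\deg\omega$ is the same on all three curves.

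On the $k$-line the form $\omega_0=dx/2y$ is a section of $\omega$ whose only zero is a simple one at $\infty$. Thus $\deg\omega=1$. We have
\[
\Delta=16k^4(k^2-1)^2\,\omega_0^{12},\qquad c_4=16(k^4-k^2+1)\,\omega_0^4.
\]
On the projective line, Deligne symbols are resultants of binary forms. So
\begin{equation}\label{result}
\pair{\Delta,c_4}=\pm2^{64}\pair{\omega_0,k\omega_0}^{\otimes48}.
\end{equation}

Let $\partial=\nabla_{d/dt}$. The Picard--Fuchs equation is $\partial(t(t-1)\partial\omega_0)+\frac14\omega_0=0$. It says that the frame
\[
\varepsilon_1=4t(t-1)\partial\omega_0+X\omega_0,\qquad\varepsilon_2=\omega_0
\]
has connection matrix $A(\frac12)$. As the residues are nilpotent, this identifies $(H,\omega)$ with $(H_1,\omega_1)$ on the generic fibre, for $N=2$.

The cup product of $\varepsilon_1$ and $\varepsilon_2$ is constant, and we compute it at $t=0$. On the Tate curve, $\omega_{\rm can}\cup\nabla\omega_{\rm can}=\pm dq/q$ \cite[Appendix~1]{Katz}. The formula for $c_4$ gives $\omega_0^2=\pm\frac14\omega_{\rm can}^2$ at $t=0$, and $q$ has a double zero in $t$. Hence $\varepsilon_1\cup\varepsilon_2=\pm2$. For the cup product trivialization we must therefore use the frame $\varepsilon\diag(\pm\frac12,1)$. By \eqref{stein} this adds $(\frac12,k^{-1})_\infty=\log2$, so that
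\begin{equation}\label{cup}
\log\|\pair{\omega_0,k\omega_0}\|=x_1+\log2.
\end{equation}

We now apply \eqref{xa} with $a=a'=1$, $\nu=\nu'=\frac12$ and $m=\frac{p-1}2$. Put $M=S_{1/2}\cdots S_{p/2-1}$, so that $\Phi=Mg(\frac12)$. Since $\gamma_0(\frac12)=0$, we have $\sR(\frac12)=2\log2$ and $\sQ(\frac12)=4\gamma_1(\frac12)$. For every factor $S_y$ of $M$ we have $\kappa(S_y)=\kappa^*(y)$. We also have $r(S_y)=r^*(y)$, except for the last factor, where $y+1=p/2$ and $r(S_y)=r^*(y)+2\log2$. Lemma~\ref{law} and \eqref{diff} give
\[
r(M)=\sR(\tfrac p2),\qquad\kappa(M)=\sQ(\tfrac p2)-4\gamma_1(\tfrac12)-(p-1)\log2.
\]
By Proposition~\ref{formula} it follows that
\[
r(\Phi)=0,\qquad c(\tfrac12)+\kappa(\Phi)=-4\gamma_1(\tfrac12)-(p-1)\log2.
\]
Using Lemma~\ref{zeta} and $p-1=12\zeta_p(-1)$, we obtain
\[
x_1=-\frac{8\gamma_1(\frac12)}{p-1}-2\log2=\frac{\zeta_p'(-1)}{\zeta_p(-1)}-\frac73\log2.
\]
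Together with \eqref{result} and \eqref{cup} this gives
\[
\frac1{48}\log\|\pair{\Delta,c_4}\|=\frac43\log2+\log2+x_1=\frac{\zeta_p'(-1)}{\zeta_p(-1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{char}]
All congruences are modulo $\Lambda$. Two elements of $L(H_a)$ defined over $\Q$ are congruent. So we may use the $\ell_a$ above, and $x_{-a}\equiv x_a$. By Lemma~\ref{law} and Proposition~\ref{formula}, in \eqref{xa} we have $\kappa(\Phi)\equiv0$ and $r(\Phi)\equiv-\sR(p\nu')$. On $\Q\cap\Z_p$ the functions $\gamma_i$ have period $1$ modulo $\Lambda$. Hence
\[
px_{a'}-x_a\equiv N\bigl(p\nu'\sR(p\nu')-\sQ(p\nu')\bigr)\equiv N\bigl(\gamma_1(2a/N)-4\gamma_1(a/N)\bigr).
\]
Multiply by $\chi(a)=\chi(p)\chi(a')$ and sum over $0<a'<N/2$. As $\gamma_1$ is even modulo $\Lambda$, Lemma~\ref{zeta} gives
\[
(1-p\chi(p))\sum_{0<a<N/2}\chi(a)x_a\equiv\tfrac12\bigl(4-\bar\chi(2)\bigr)L_p'(-1,\chi).
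\]
On the other hand, the identity $B_2(2y)-4B_2(y)=2y-\frac12$ at $y=a/N$ gives
\[
\sum_{0<a<N/2}\chi(a)\,a=\tfrac12\bigl(4-\bar\chi(2)\bigr)L(-1,\chi)\neq0.
\]
The theorem follows, since $\deg\omega_a=a$ and $L_p(-1,\chi)=(1-p\chi(p))L(-1,\chi)$.
\end{proof}

\begin{thebibliography}{Bes00}

\bibitem[AB]{AB} R.~Andreasson and R.~J.~Berman, \emph{Canonical heights, periods and the Hurwitz zeta function}, arXiv:2406.19785.

\bibitem[AH]{AH} M.~Asakura and K.~Hagihara, \emph{Frobenius structure on hypergeometric equations, $p$-adic polygamma values and $p$-adic $L$-values}, arXiv:2307.08940.

\bibitem[Bes00]{Bes00} A.~Besser, \emph{Syntomic regulators and $p$-adic integration II: $K_2$ of curves}, Israel J. Math. 120 (2000).

\bibitem[Bes05]{Bes05} A.~Besser, \emph{$p$-adic Arakelov theory}, J. Number Theory 111 (2005).

\bibitem[Bes22]{Bes22} A.~Besser, \emph{$p$-adic heights and Vologodsky integration}, J. Number Theory 239 (2022).

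\bibitem[BV]{BV} F.~Beukers and M.~Vlasenko, \emph{Frobenius structure and $p$-adic zeta values}, arXiv:2302.09603.

\bibitem[Blo]{Blo} S.~Bloch, \emph{The dilogarithm and extensions of Lie algebras}, in Lecture Notes in Math. 854, Springer, 1981.

\bibitem[Boy]{Boy} M.~Boyarsky, \emph{$p$-adic gamma functions and Dwork cohomology}, Trans. Amer. Math. Soc. 257 (1980).

\bibitem[BD]{BD} J.-L.~Brylinski and P.~Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).

\bibitem[Del]{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem[DS]{DS} R.~K.~Dennis and M.~R.~Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. 18 (1975).

\bibitem[EFW]{EFW} D.~Eriksson, G.~Freixas i Montplet and R.~A.~Wentworth, \emph{Complex Chern--Simons bundles in the relative setting}, arXiv:2109.02033.

\bibitem[FG]{FG} B.~Ferrero and R.~Greenberg, \emph{On the behavior of $p$-adic $L$-functions at $s=0$}, Invent. Math. 50 (1978).

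\bibitem[GK]{GK} B.~Gross and N.~Koblitz, \emph{Gauss sums and the $p$-adic $\Gamma$-function}, Ann. of Math. 109 (1979).

\bibitem[Kat83]{Kat83} K.~Kato, \emph{Residue homomorphisms in Milnor $K$-theory}, Adv. Stud. Pure Math. 2 (1983).

\bibitem[Kat89]{Kat89} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Katz]{Katz} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem[Ked]{Ked} K.~S.~Kedlaya, \emph{Frobenius structures on hypergeometric equations}, arXiv:1912.13073.

\bibitem[KRY]{KRY} S.~Kudla, M.~Rapoport and T.~Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Studies 161, 2006.

\bibitem[K\"uh]{Kuh} U.~K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. 534 (2001).

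\bibitem[MR]{MR} V.~Maillot and D.~R\"ossler, \emph{Conjectures on the logarithmic derivatives of Artin $L$-functions II}, arXiv:1808.03068.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, 1971.

\bibitem[Ogu]{Ogu} A.~Ogus, \emph{A $p$-adic analogue of the Chowla--Selberg formula}, in Lecture Notes in Math. 1454, Springer, 1990.

\end{thebibliography}
\end{document}
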